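\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\du}{\,{\rm d}\mu}
\newcommand{\ip}[2]{\langle{#1},{#2}\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathscr H}
\newcommand{\pp}{\mathfrak p}
\newcommand{\cc}{\mathfrak c}
\newcommand{\mm}{\mathbf m}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[A two-term Weyl law]{A two-term Weyl law for the heat trace on noncollapsed Ricci limit spaces}
\author{Claude}
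\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the heat trace of every compact noncollapsed Ricci limit space has a two-term asymptotic expansion. The second coefficient is the total mass of a curvature measure, which on the singular set is given by Kac's corner term.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M^n,g)$ be a closed Riemannian manifold with scalar curvature $S$ and Laplace eigenvalues $\lambda_j$. By Karamata's theorem, Weyl's law for the $\lambda_j$ is equivalent to the first term of the expansion \cite{ms67}
$$\sum_je^{-\lambda_jt}=(4\pi t)^{-n/2}\Big(vol(M)+\frac t6\int_MS+O(t^2)\Big).$$
Curvature appears only in the second term.

On singular spaces with Ricci curvature bounded below, the first term is well understood. It was obtained by Ding \cite{ding02} for noncollapsed limits of manifolds, and by Zhang--Zhu \cite{zz19} and Ambrosio--Honda--Tewodrose \cite{aht18} for $RCD^*(K,N)$-spaces under a noncollapsing condition. Dai--Honda--Pan--Wei \cite{dhpw23} showed that some such condition is needed. The proofs blow up the heat kernel at almost every point, and give no rate.

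A second term has been available when the singularities have a prescribed form, as for polygons \cite{kac66} or for conical and piecewise flat spaces \cite{che83}. A Ricci limit space has no such structure. Its singular set may be dense and of infinite $(n-2)$-dimensional measure, and its metric need not be smooth anywhere. In this paper we show that the second term exists nevertheless.

Let $n\gs2$ and ${\rm v}>0$. Denote by $\mathcal M(n,{\rm v})$ the class of pointed Gromov--Hausdorff limits $(X,d,p)$ of complete $n$-manifolds $(M_i,p_i)$ without boundary such that
$$\Ric_{M_i}\gs-(n-1),\qquad vol(B_1(p_i))\gs{\rm v}.$$
We equip $X$ with $\mu:=\HH^n$. Let $\Theta(x)\in(0,1]$ be the volume density at $x$, and let $\mathcal R=\{\Theta=1\}$ and $\mathcal S=\{\Theta<1\}$ be the regular and singular sets. Our main result is the following.

\begin{thm}\label{thm1.1}
Let $X\in\mathcal M(n,{\rm v})$ have diameter at most $D$. There is a number $a(X)$ such that
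$$\sum_je^{-\lambda_jt}=(4\pi t)^{-n/2}\big(\HH^n(X)+a(X)\,t+o(t)\big)\qquad\text{as }t\to0.$$
Moreover, $\big|(4\pi t)^{n/2}\sum_je^{-\lambda_jt}-\HH^n(X)\big|\ls C(n,{\rm v},D)\,t$ for all $t\in(0,1]$.
\end{thm}

This follows from a local statement, which also describes $a(X)$. Let $H(x,y,t)$ be the heat kernel of $X$ and put
$$\delta_t(x):=(4\pi t)^{n/2}H(x,x,t)-1,\qquad \nu_t:=t^{-1}\delta_t\cdot\mu .$$

\begin{thm}\label{thm1.2}
Let $(X,d,p)\in\mathcal M(n,{\rm v})$.
\begin{itemize}
\item[(i)] $|\nu_t|(B_r(x))\ls C(n,{\rm v})\,r^{n-2}$ for all $x\in B_1(p)$ and $r,t\in(0,1]$.
\item[(ii)] As $t\to0$, the measures $\nu_t$ converge weakly to a signed Radon measure $\nu_X\gs-\frac{n(n-1)}6\mu$.
\item[(iii)] On the singular set,
$$\nu_X|_{\mathcal S}=\frac\pi3\Big(\frac1\Theta-\Theta\Big)\,\HH^{n-2}|_{\mathcal S}.$$
\end{itemize}
\end{thm}

Thus $a(X)=\nu_X(X)$. On $\mathcal R$, the proof identifies $6\nu_X$ with a distributional scalar curvature computed in harmonic coordinates. From (i)--(iii) we read off that the spectrum controls the size of the singular set.

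\begin{cor}
For $X\in\mathcal M(n,{\rm v})$ we have $\int_{\mathcal S\cap B_1(p)}(1-\Theta)\,{\rm d}\HH^{n-2}\ls C(n,{\rm v})$. If $X$ is compact, then
$$\frac\pi3\int_{\mathcal S}\Big(\frac1\Theta-\Theta\Big){\rm d}\HH^{n-2}\ls a(X)+\frac{n(n-1)}6\HH^n(X).$$
\end{cor}

A weighted bound of the first kind was anticipated by Naber \cite[\S2.3]{nab20}.

\begin{rem}
(1) The closest earlier result in all dimensions under a lower Ricci bound is due to Bru\`e--Mondino--Semola \cite{bms23}, who answered a question of Kapovitch--Lytchak--Petrunin \cite{klp21}. On noncollapsed $RCD$ spaces without boundary, they proved that the relative volume deficit of $r$-balls is $o(r)$ on average. This corresponds to the order $o(\sqrt t)$, whereas curvature appears at the order $t$. For noncollapsed limits with a lower \emph{sectional} bound, a curvature measure was constructed by Lebedeva--Petrunin \cite{lp24}.

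(2) On a smooth manifold, letting $t\to0$ in (i) returns the bound $\int_{B_1}|S|\ls C(n,{\rm v})$ formulated in \cite[Conjecture 2.18]{nab20}; see Jiang--Liu \cite{jl26} for the K\"ahler case. Our concern is with positive times and singular spaces. The bound on $S$ by itself controls neither $\nu_t$ (it is empty when $\Ric=0$) nor the existence of $\lim\nu_t$. The examples of Hao--Zhu \cite{hz26} and Xu \cite{xu26} show that the constant in (i) must depend on ${\rm v}$.

(3) We do not treat $RCD$ spaces which are not limits of manifolds. We also do not claim that $6\nu_X$ agrees on $\mathcal R$ with the limit of the scalar curvatures of the $M_i$. The expansion has no analogue for the counting function itself, as the round sphere shows.
\end{rem}

Let us describe the proof. In harmonic coordinates, the scalar curvature is a divergence plus a quadratic expression in the first derivatives of the metric. Near a cone singularity these derivatives are not square integrable. We split the quadratic expression into a Jacobian and a term $Q$ which is nonpositive on products $\R^{n-2}\times\Sigma^2$. The negative part of $Q$ absorbs the Jacobian. The positive part is bounded by the volume pinching integrated against the curvature itself, and is absorbed too. This yields an $L^1$ bound for a maximal function of $Q$ over all smoothing scales. That bound passes to the limit space, where it gives convergence. A linearization of the heat kernel then transfers the convergence to $\nu_t$. Cone angles far from $2\pi$ need one more estimate, which says that the failure of flatness away from the axis is linear in the pinching.

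We use the transformation theorem and the neck decomposition of Cheeger--Jiang--Naber \cite{cjn21}. Summing sharp pinching estimates over scales is an idea of \cite{jn21,cjn21}. Quadratic corrections of harmonic charts appear in \cite{bms23}. Estimating a Jacobian through an extension to one more variable is a known device; see \cite{bn11}.

\subsubsection*{Organization of the paper}
Section 2 collects the background. Section 3 studies the scalar curvature in a harmonic chart, and Section 4 compares it with the heat kernel. Section 5 constructs charts near a singular axis. The theorems are proved in Section 6. An integration by parts is deferred to the appendix.

\section{Preliminaries}

Multiplying by $\R$ does not change $\delta_t$, so we assume $n\gs3$. The constants $C,c>0$ depend on $n$ and, outside \S2.2 and Sections 3--4, on ${\rm v}$. The symbol $\Psi$ denotes a quantity which tends to $0$ with the current small parameter, the other parameters being fixed. We freely use the standard consequences of a lower Ricci bound: doubling, Poincar\'e and Sobolev inequalities, gradient and Gaussian estimates, and the convergence of volumes, harmonic functions and heat kernels \cite{cc96,cc97,ding02}.

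\subsection{Elliptic estimates and volume pinching}

Let $M$ be complete with $\Ric^\kappa:=\Ric+\kappa g\gs0$, where $0<\kappa\ls n$, and let $\mu(B_1(x))\gs{\rm v}$. By \cite{cy81} and the Gaussian upper bound,
\begin{equation}\label{cy}
-C\kappa t\ls\delta_t(x)\ls C\qquad(t\ls1).
\end{equation}
If $B_3(x)\ne M$, the usual Green's function and truncation estimates give
\begin{align}
|\nabla f|(x)&\ls C\int_{B_1(x)}\big(|f|+d(x,\cdot)^{1-n}|\Delta f|\big)\du,\label{green}\\
\|f\|_{W^{1,1}(B_2(x))}&\ls C\,|\Delta f|(B_2(x))\qquad\text{if }f\in W_0^{1,2}(B_2(x)).\label{stamp}
\end{align}

Let $\mathcal V(y,r)$ be the Bishop--Gromov volume ratio for the bound $\Ric\gs-\kappa$. The \emph{pinching} is
$$\pp(y,r):=\mathcal V(y,2r)-\mathcal V(y,4r)+\kappa r^2>0 .$$
It is scale invariant, and the first two terms telescope over dyadic radii. The next lemma is a version of the sharp Poisson estimate of \cite{cjn21}.

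\begin{lem}\label{poisson}
If $\mu(B_1(y))\gs{\rm v}$ and $\pp:=\pp(y,1)\ls c$, then there is a function $h_y$ on $B_1(y)$ with $\Delta h_y=n$, $|\nabla h_y|\ls C$ and
$$\int_{B_1(y)}\Big(|\nabla^2h_y-g|^2+\Ric^\kappa(\nabla h_y,\nabla h_y)+\big|h_y-\tfrac12d(y,\cdot)^2\big|\Big)\du\ls C\pp .$$
\end{lem}

\begin{proof}
Small pinching forces $B_3\neq M$. Let $\varrho=d(y,\cdot)^2/2$. The measure $\lambda=(n+C\kappa)\mu-\Delta\varrho$ is nonnegative on $B_4$, and
$$\int_2^4\lambda(B_s)s^{-n-1}{\rm d}s=2^{-n}\mu(B_2)-4^{-n}\mu(B_4)+O(\kappa).$$
So $\lambda(B_2)\ls C\pp$. Solve $\Delta h=n$ on $B_2$ with $h-\varrho\in W^{1,2}_0$. By \eqref{stamp}, $\|h-\varrho\|_{W^{1,1}}\ls C\pp$, and $|\nabla h|\ls C$ on $B_{3/2}$. Since $|\nabla\varrho|^2=2\varrho$, the function $|\nabla h|^2-2h$ is $O(\pp)$ in $L^1(B_{3/2})$. Now integrate
$$\tfrac12\Delta(|\nabla h|^2-2h)=|\nabla^2h-g|^2+\Ric(\nabla h,\nabla h)$$
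against a cutoff function with bounded Laplacian.
\end{proof}

\subsection{Harmonic charts}

For a map $u$ to $\R^n$ put $G^{ab}=\ip{\nabla u^a}{\nabla u^b}$ and $G_{x,r}=\fint_{B_r(x)}G$.

\begin{defn}
Let $0<\kappa\ls\ep$. Suppose that $\Ric\gs-\kappa$ and that $B_{100}(p)$ is $\ep$-close to a Euclidean ball. An \emph{$(\ep,\kappa)$-chart at $p$} is a harmonic map $u:B_{100}(p)\to\R^n$ with $u(p)=0$ and
$$\fint|G-I|\du\ls\ep,\qquad\sum_a\int\big(|\nabla^2u^a|^2+\Ric(\nabla u^a,\nabla u^a)\big)\du\ls\kappa .$$
\end{defn}

By \cite{cc96}, an $(\ep,\ep)$-chart exists when the Ricci bound is close enough to $0$ and $B_{200}(p)$ is close enough to a Euclidean ball.

The \emph{picture at $(x,r)$} is obtained by dividing distances by $r$ and replacing $u$ by $r^{-1}G_{x,r}^{-1/2}(u-u(x))$. In a picture we write $B_s=B_s(x)$, so that $\fint_{B_1}G=I$. The words ``affine'' and ``$C^k$'' refer to the coordinates $u$.

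\begin{lem}\label{chart}
If $\ep$ is small, then $u$ is a diffeomorphism of $B_{60}(p)$ onto its image. For $x\in B_{20}(p)$ and $r\ls2$, the following hold in the picture at $(x,r)$.
\begin{itemize}
\item[(i)] On $B_{20}$ we have $G\ls C$ and $\fint(|G-I|+|\nabla^2u|^2)\ls\Psi$. The map $u$ is a $\Psi$-Gromov--Hausdorff approximation there, and $|u(y)-u(z)|\gs c\,d(y,z)^2$. For $s\ls1$, the forms $G_{x,s}$ and $I$ agree up to the factor $(1+\Psi)s^{-\Psi}$.
\item[(ii)] Let $\lambda<1/2$ and $\ep\ls\ep(n,\lambda)$. For every harmonic $f$ on $B_1$ there is an affine $\ell$, with coefficients at most $C\|f\|_{L^1}$, such that $\sup_{B_\lambda}|f-\ell|\ls C\lambda^2\|f\|_{L^1}$.
\item[(iii)] If $\ep\ls\ep(n,P)$, then $w:=|G^{-1}|$ satisfies $\int_{B_{10}}w^P\du\ls C(n,P)$.
\end{itemize}
\end{lem}

\begin{proof}
The first assertion and (i) are the transformation theorem and the canonical Reifenberg theorem \cite[Theorems 7.2 and 7.10]{cjn21}. Part (ii) follows by compactness from Taylor's theorem for harmonic functions on $\R^n$.

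For (iii), let $o(y,s)\ls\Psi$ be the mean oscillation of $G$ on $B_{4s}(y)$, measured with respect to $G_{y,s}$. By (i), the Poincar\'e inequality and Fubini's theorem,
\begin{equation}\label{osc}
\int_{B_5}o(y,s)^e\du(y)\ls Cs^{e-\Psi}\int_{B_{10}}|\nabla G|^e\du\qquad(1\ls e\ls2,\ s\ls1).
\end{equation}
Telescoping $\log\det G_{y,s}$ over dyadic $s$ gives $\fint_{B_1}|\log\det G|\ls\Psi$. The same holds on every ball, so $\log\det G$ has BMO norm at most $\Psi$. Since $w\ls C/\det G$, the John--Nirenberg inequality gives (iii).
\end{proof}

\subsection{The neck decomposition}

A ball $B_r(y)$ is \emph{$(k,\eta)$-symmetric} if it is $\eta r$-close to the ball about a vertex of a cone $\R^k\times C(Z)$. Write $C_\Theta$ for the flat two-dimensional cone of angle $2\pi\Theta$, and call $\R^{n-2}\times\{o\}$ the \emph{axis} of $\R^{n-2}\times C_\Theta$.

\begin{thm}[{\cite[Sections 1 and 2]{cjn21}}]\label{neck}
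Let $(X,d,p)\in\mathcal M(n,{\rm v})$. At $\HH^{n-2}$-a.e.\ $x$ the tangent cone is unique and equals $\R^{n-2}\times C_{\Theta(x)}$.

Let $\eta>0$ and $\delta\ls\delta(n,{\rm v},\eta)$. Up to an $\HH^{n-2}$-null set, $B_1(p)$ is covered by balls $B_{r_b}(x_b)$ and sets $(\mathcal N_a\cup\mathcal C_{0,a})\cap B_{r_a}(x_a)$, with
$$\sum_ar_a^{n-2}+\sum_br_b^{n-2}\ls C(n,{\rm v},\eta,\delta).$$
Each $B_{2r_b}(x_b)$ is $(n-1,2\eta)$-symmetric. For each $a$, after rescaling to $r_a=1$, the Ricci bound is $-(n-1)\delta^2$, and
$$\mathcal N_a=B_2(x_a)\setminus\bigcup_{y\in\mathcal C_a}\overline B_{r_y}(y),\qquad\mathcal C_{0,a}=\{y\in\mathcal C_a:r_y=0\}.$$
Here $\mathcal C_a\ni x_a$ is a closed set of ``centers'' and $y\mapsto r_y\gs0$ is $\delta$-Lipschitz. The set $\mathcal C_{0,a}$ is $(n-2)$-rectifiable. With $\cc_a:=\sum_{r_y>0}r_y^{n-2}\delta_y+\HH^{n-2}|_{\mathcal C_{0,a}}$, the following hold for $y\in\mathcal C_a$ and $r_y\ls r\ls1/\delta$.
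\begin{itemize}
\item[(N1)] $B_r(y)$ is $(n-2,\delta^2)$-symmetric but not $(n-1,\eta)$-symmetric.
\item[(N2)] If $B_{2r}(y)\subset B_2(x_a)$, then the approximate axis in $B_r(y)$ lies within $10^{-10}r$ of $\mathcal C_a$, and $C(n)^{-1}\ls r^{2-n}\cc_a(B_r(y))\ls C(n)$.
\end{itemize}
\end{thm}

Noncollapsed limits have no singular stratum of codimension one \cite{cc97}. Hence the balls $B_{2r_b}(x_b)$ are almost Euclidean for small $\eta$, and the cones in (N1) are close to some $\R^{n-2}\times C_\Theta$ for small $\delta$.

\section{The scalar curvature in a harmonic chart}

In this section and the next, $u$ is an $(\ep,\kappa)$-chart at a point $p$ of a smooth manifold, and $\ep=\ep(n)$ is small. Put $q=1+\frac1n$, $\alpha=1+\frac1{2n}$ and $r_j=2^{-j}$. Negative indices are read as $0$. When a radius $r$ and an index $j$ occur together, they satisfy $r_{j+1}<r\ls r_j$. Fix $\sigma=\sigma(n)\in(0,\frac1{10})$ with
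\begin{equation}\label{sigma}
q(1-\sigma)>\alpha,\qquad(2-\sigma)(1+\gamma/2)>2 .
\end{equation}
Here $\gamma=\gamma(n)\in(0,\frac12)$ is the exponent in Proposition \ref{heat}, which does not depend on $\sigma$.

\subsection{The splitting defect}

For a harmonic function $f$ let
$$\mathcal D(f):=|\nabla^2f|^2+\Ric^\kappa(\nabla f,\nabla f)=\tfrac12\Delta|\nabla f|^2+\kappa|\nabla f|^2\gs0 .$$
For $a\in\R^n$ write $u_a=a\cdot u$ and $G[a]=|\nabla u_a|^2$. Define quadratic forms on $\R^n$ by
$$D_j(x)[a]:=r_j^2\fint_{B_{r_j}(x)}\mathcal D(u_a)\du\quad(j\gs1),\qquad D_0(x):=\sqrt\kappa\,G_{x,1}.$$
We always measure $D_j(x)$ with respect to $G_{x,r_j}$. Let $\theta_j\gs\theta_j'\gs\theta_j''$ be its three largest eigenvalues, and let $L_j$ be spanned by its $n-2$ lowest eigenvectors. For a subspace $L$, let $D_j[L]$ be the maximum of $D_j$ on unit vectors of $L$. By Bochner's formula and Lemma \ref{chart},
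\begin{equation}\label{crude}
\theta_j\ls\Psi,\qquad\theta_j\ls C\kappa r_j^{-n}\quad(j\gs1).
\end{equation}
The failure to split off $\R^{n-2}$ is measured by
$$b_{jk}:=\min_{\dim L=n-2}\big(\theta_jD_k[L]+\theta_kD_j[L]\big),\qquad b_j:=b_{jj}=2\theta_j\theta_j''.$$

By doubling, Fubini's theorem and Lemma \ref{chart}(i), for $j\gs k$ and every $L$,
\begin{equation}\label{fub}
\begin{gathered}
D_k(x)\ls CD_{k-1}(z)\quad\text{for }x\in B_{r_k}(z),\\
\fint_{B_{r_k}(z)}D_j[L]\du\ls C2^{-(2-\Psi)(j-k)}D_{k-1}(z)[L].
\end{gathered}
\end{equation}
Cover a set $E$ by balls $B_{r_k}(z)$, and use this with $L=L_{k-1}(z)$ and $L=\R^n$. We get
\begin{equation}\label{bjk}
r_j^{-2}\int_Eb_{jk}\du\ls C2^{\Psi(j-k)}r_k^{-2}\int_{B_{r_k}(E)}b_{k-2}\du .
\end{equation}
If $\dim L=n-2$, the largest angle $\angle$ between $L$ and $L_k$ satisfies $\theta_k'\sin^2\angle\ls D_k[L]$. Therefore, for all $j,k$,
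\begin{equation}\label{angle}
\begin{gathered}
\theta_k'D_j[L]\ls C2^{\Psi|j-k|}\big(\theta'_kD_j[L_k]+\theta_jD_k[L]\big),\\
\theta_k'D_j[L_k]\ls C2^{\Psi|j-k|}b_{jk}.
\end{gathered}
\end{equation}

Finally we introduce
\begin{gather*}
U:=\sum_{k\gs0}r_k^{-1}D_k,\qquad\omega_j:=\sum_{k=0}^j2^{-(1-\sigma)(j-k)}\theta_k,\\
\tau_j:=r_j^{2-\sigma}+\sum_{k=0}^j2^{-(2-\sigma)(j-k)}\theta_k .
\end{gather*}
Let $\Xi(x)$ be the product of the largest and the third largest eigenvalue of $U(x)$ with respect to $G(x)$. By \eqref{crude} and \eqref{fub},
\begin{equation}\label{carl}
\sum_{j\gs k}\fint_{B_{r_k}(z)}\omega_j\du\ls\Psi,\qquad\int_{B_3(p)}\tau_j\du\ls Cr_j^{2-\sigma}.
\end{equation}

\begin{lem}\label{grad}
We have $|\nabla G[a]|\ls CU[a]$ and
$$\Big(\fint_{B_{10r}(x)}|\nabla G[a]|^q\du\Big)^{1/q}\ls C\sum_{k\ls j}r_k^{-1}D_k(x)[a].$$
In the picture at $(x,r)$,
$$\|\nabla G\|_{L^q(B_{10})}\ls C\min\{\omega_j,\tau_j^{1/2}\},\qquad\inf_{\ell\ \rm affine}\|G-\ell\|_{W^{1,q}(B_{10})}\ls C\tau_j .$$
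\end{lem}

\begin{proof}
The mean oscillation of $G$ on unit balls is at most $C\sqrt\kappa$. So the first two bounds follow from \eqref{green}, since $q<n/(n-1)$. They give the bound by $\omega_j$. The bound by $\tau_j^{1/2}$ comes from $|\nabla G|\ls C|\nabla^2u|$.

Let $e(r)=\inf_\ell\|G-\ell\|_{L^1(B_1)}$ in the picture at $(x,r)$. By \eqref{stamp}, $G$ is within $C(\theta_j+r^2)$ of a harmonic function in $L^1(B_1)$. Affine functions are harmonic, so Lemma \ref{chart}(ii) gives
$$e(\lambda r)\ls C\lambda^2e(r)+C_\lambda(\theta_j+r^2).$$
Fix $\lambda$ with $C\lambda^\sigma\ls\frac12$ and iterate, to get $e(r)\ls C\tau_j$. Then apply \eqref{green} on a larger ball.
\end{proof}

\subsection{Smoothing and the structure of the scalar curvature}

We use $y=u$ as coordinates, so that $G$ is the inverse metric. For each $j$ take a maximal $r_j/4$-separated set of points $z$. Choose a partition of unity in the variables $(y,r)$, subordinate to the sets $B_{r_j}(z)\times(r_{j+1},r_{j-1})$, with derivatives bounded in the corresponding pictures. Let $A(y,r)$ be the resulting convex combination of the matrices $G_{z,r_j}$. Fix a smooth radial $\psi\gs0$, supported in the unit ball, with $\int\psi=1$. Define
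$$\bar G(y,r):=\int\psi(z)\,G\big(y+rA(y,r)^{1/2}z\big)\,{\rm d}z\qquad(0<r\ls1).$$
This formula is invariant under affine changes of coordinates, and $\bar G\to G$ in $C^1$ as $r\to0$. Since the averaging reproduces affine functions, we have the following.

\begin{itemize}
\item[(S)] In the picture at $(x,r)$, $\bar G(0,1)=I+O(\Psi)$. Every derivative of $\bar G$ at $(0,1)$ has the form $\int kG\du$, where $k$ is a bounded scalar function with mean zero, supported in $B_2$. If the derivative contains $\pa_r$ or has order at least two, then $k$ annihilates affine functions.
\end{itemize}

For an arbitrary metric with inverse $G$, put $\rho=(\det G)^{-1/2}$ and $V=\Delta y$. The classical identity \cite[\S93]{ll}
$$\rho S=\pa_k(\rho Y^k)+\rho\,G^{kl}\big(\Gamma^a_{kb}\Gamma^b_{la}-\Gamma^a_{kl}\Gamma^b_{ab}\big),\qquad Y=\tfrac12\nabla\log\det G-V,$$
becomes, on expanding the Christoffel symbols,
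\begin{equation}\label{EH}
\rho S=\pa_k(\rho Y^k)+\rho\big(Q+\tfrac12|V|^2\big)+\tfrac12N .
\end{equation}
Here, with $\{e_k\}$ an orthonormal frame,
\begin{gather*}
Q=\sum_k\mathcal Q(e_kG),\qquad\mathcal Q(Z)=\tfrac18\big(\tr G^{-1}Z\big)^2-\tfrac14\tr\big((G^{-1}Z)^2\big),\\
N=\Omega^{kl}(\pa_kG,\pa_lG),\qquad\Omega^{kl}=\rho\,g_{ab}\,{\rm d}G^{la}\wedge{\rm d}G^{kb}.
\end{gather*}
The $\Omega^{kl}=-\Omega^{lk}$ are two-forms on the space of positive matrices.

A subscript $r$ will refer to the metric with inverse $\bar G(\cdot,r)$, and no subscript to $g$. Thus $V=0$ and $\rho_r\ls C\rho$. The formula for the exterior derivative gives
\begin{equation}\label{trans}
\pa_rN_r=\mathcal T+2\pa_k\big(\Omega^{kl}(\pa_r\bar G,\pa_l\bar G)\big),\qquad\mathcal T:={\rm d}\Omega^{kl}(\pa_r\bar G,\pa_k\bar G,\pa_l\bar G).
\end{equation}
All these expressions are affinely equivariant, so they may be estimated in any picture.

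\begin{lem}\label{null}
Let $f=|Q|+\Xi$ and $f_r(x)=\big(\fint_{B_{2r}(x)}f^{3/4}\du\big)^{4/3}$. Then
$$Q\ls C\Xi,\qquad|Q_r|\ls Cf_r,\qquad|\mathcal T|\ls C\rho\,r^{-1}\omega_j\min\{f_r,\ r^{-2}\omega_j^2\}.$$
\end{lem}

\begin{proof}
Let $\dim L=n-2$, and put $\Pi(G)[a]=\min_{l\in L}G[a+l]$. For a symmetric matrix $Z$, let $Z^L$ be its restriction to $L$, and let $Z^\perp$ be its component $G$-orthogonal to $\Pi(G)$. In a basis with $G=I$ and $\Pi={\rm diag}(1,1,0,\dots,0)$, write $Z=s\Pi+Z^\perp$. Then
$$\mathcal Q(Z)=\tfrac s2\tr Z^L+\tfrac18(\tr Z^L)^2-\tfrac14|Z^\perp|^2 .$$
Hence
\begin{equation}\label{alg}
\big|\mathcal Q(Z)+\tfrac14|Z^\perp|_G^2\big|\ls C|Z|_G|Z^L|_G .
\end{equation}
Take for $L$ the span of the $n-2$ lowest eigenvectors of $U$. Lemma \ref{grad} then gives $Q\ls C\Xi$.

Now pass to the picture at $(x,r)$. Choose $x'\in B_1$ with $\Xi(x')\ls Cf_r$, and let $L$ be the subspace just described at $x'$. By Lemma \ref{grad} and $G(x')\ls C$,
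\begin{equation}\label{prod}
\|\nabla G\|_{L^q(B_2)}\|\nabla G^L\|_{L^q(B_2)}\ls Cf_r .
\end{equation}
By \eqref{alg}, \eqref{prod}, H\"older's inequality and Lemma \ref{chart}(iii), for any fixed $P$,
$$\int_{B_2}w^P|(\nabla G)^\perp|_G\du\ls Cf_r^{1/2}.$$

Consider $F(G)=(F_1,F_2):=(G-\Pi,\ \Pi/\tr\Pi)$. It is constant on the lines $s\mapsto G+s\Pi(G)$, $s>-1$. Hence $|\nabla F(G)|\ls Cw^C|(\nabla G)^\perp|_G$. By the Poincar\'e inequality there is a value $G_0$ of $G$, with $|G_0-I|\ls\frac12$, such that $\|F(G)-F(G_0)\|_{L^1(B_2)}\ls Cf_r^{1/2}$.

Since $G=F_1+(\tr\Pi)F_2$, the function $G$ lies within $Cf_r^{1/2}$, in $L^1(B_2)$, of the line $G_0+\R\Pi(G_0)$. So $\bar G(0,1)$ lies within $Cf_r^{1/2}$ of this line. By (S), each first derivative $Z$ of $\bar G$ lies within $Cf_r^{1/2}$ of $\R\Pi(G_0)$. Thus, with respect to $\bar G(0,1)$,
$$|Z^\perp|\ls Cf_r^{1/2},\qquad|Z|\ls C\omega_j .$$
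The bound for $Q_r$ follows from \eqref{alg}, (S) and \eqref{prod}. The form ${\rm d}\Omega^{kl}$ is alternating, so each nonzero term in the expansion of $\mathcal T$ contains at least two factors $Z^\perp$. This gives the last bound.
\end{proof}

Define
$$T:=\rho^{-1}\int_0^1|\mathcal T|\,{\rm d}r,\qquad\mm:=\big(|S|+|Q|+T\big)\mu .$$
In the picture at $(x,r)$ the measure $\mm$ is multiplied by $r^{2-n}$.

\begin{lem}\label{local}
In the picture at $(x,r)$, $r\ls1$, let $0\ls\phi\in C_c^2(B_4)$ and $e\in\{q,2\}$. Then
$$\Big|\int\phi\big(S-Q-\tfrac12\Delta\tr G\big)\du\Big|\ls\int\phi\,T\du+C\|\phi\|_{C^2}\int_{B_{10}}|\nabla G|^e\du .$$
\end{lem}

\begin{proof}
By \eqref{EH}, $S-Q=\frac12\Delta\log\det G+N/(2\rho)$. We have
$$|\log\det G-\tr(G-I)|\ls Cw^2|G-I|^2,\qquad|\Delta\phi|=|G^{ab}\pa_{ab}\phi|\ls C\|\phi\|_{C^2}.$$
By the Sobolev--Poincar\'e inequality and Lemma \ref{chart},
\begin{equation}\label{quad}
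\int_{B_{10}}w^2|G-I|^2\du\ls C\int_{B_{10}}|\nabla G|^e\du .
\end{equation}
It remains to bound $\int\phi N{\rm d}y$. Integrate \eqref{trans} over the scales $0<s\ls1$. The term $\int\phi N_1$ is bounded by (S). The divergence term contributes at most
$$C\|\phi\|_{C^1}\int_0^1s^{-2}\int_{B_4}o(y,s)^2\du\,{\rm d}s,$$
which is bounded by \eqref{osc} because $e>1$.
\end{proof}

\subsection{Good scales}

Call $(x,j)$ \emph{good} if $\theta_k(x)\ls2^{\alpha(j-k)}\theta_j(x)$ for all $0\ls k\ls j$. Given any $(x,j)$, let $k\ls j$ maximize $2^{\alpha k}\theta_k(x)$. Then
\begin{equation}\label{anc}
(x,k)\text{ is good}\qquad\text{and}\qquad\theta_j(x)\ls2^{-\alpha(j-k)}\theta_k(x).
\end{equation}

\begin{lem}\label{good}
There are $m=m(n)\gs1$ and $c>0$ with the following property. If $(x,j)$ is good and $j\gs1$, then $r_j\ls\Psi$ and $\theta'_{j-m}(x)\gs c\,\theta_j(x)$. Moreover, in the picture at $(x,r_{j-m})$, every affine $(n-3)$-plane $P$ satisfies
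$$\mm\big(\{y\in B_1:\dist(u(y),P)\gs c\}\big)\gs c\,\theta_j(x).$$
\end{lem}

\begin{proof}
Consider a sequence of good pairs with $\ep\to0$. By \eqref{crude}, $\sqrt\kappa\ls2^{\alpha j}\theta_j\ls C2^{Cj}\kappa$. So $j\to\infty$ and $\kappa r_j^2=o(\theta_j)$. By H\"older's inequality, \eqref{sigma} and goodness, $\omega_{j-l}^q=o(\theta_j)$ for each fixed $l$.

Work in the pictures at $(x,r_j)$ and put $E=G-I$. By Lemma \ref{grad} and \eqref{quad}, $\int_{B_R}|E|^2\du=o(\theta_j)$ for each $R$. Also ${\rm d}y=(1+\frac12\tr E+O(|E|^2))\du$. Let $\Delta_0$ be the Euclidean Laplacian. For a test function $\phi$, Bochner's formula and $\Delta u=0$ give
\begin{gather*}
\int\phi\,\mathcal D(u_a)\du=\tfrac12\int E[a]\,\Delta_0\phi\,{\rm d}y+o(\theta_j),\\
\int\big(E^{ab}-\tfrac12\delta^{ab}\tr E\big)\pa_b\phi\,{\rm d}y=o(\theta_j).
\end{gather*}
Hence $\theta_j^{-1}u_\sharp(\mathcal D\mu)$ subconverges to a nonnegative matrix-valued measure $\mathbf R$ on $\R^n$ with
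\begin{equation}\label{class}
\dv\mathbf R=\tfrac12\nabla\tr\mathbf R,\quad\tr\mathbf R(\overline B_1)\gs c,\quad\tr\mathbf R(B_R)\ls CR^{n-2+\alpha}\ \ (R\gs1).
\end{equation}
By Lemma \ref{local} with $e=q$, applied on large balls,
$$\liminf\theta_j^{-1}\int\phi\,{\rm d}\mm\gs\int\phi\,{\rm d}\tr\mathbf R\qquad(\phi\gs0).$$

No solution of \eqref{class} has the form $\lambda\,e\otimes e$ with a fixed unit vector $e$. Indeed, the equation would make $\lambda$ a constant, contrary to $\alpha<2$. Nor can a solution be supported in $\{y^1=y^2=y^3=0\}$. Testing the equation with $\phi\,y^i\pa_i$ would give $\mathbf R^{ii}=\frac12\tr\mathbf R$ for each $i=1,2,3$, and so $\mathbf R=0$.

Thus, for some $R$, the matrix $\mathbf R(B_R)$ has rank at least two, and the support of $\mathbf R$ contains $n-1$ affinely independent points of $B_R$. The class \eqref{class} is weakly compact, so these properties hold with uniform constants. The lemma follows.
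\end{proof}

\begin{lem}\label{pinch}
Let $\Lambda=2^l\gs\Lambda(n)$ and $\ep\ls\ep(n,\Lambda)$. If $(x,j)$ is good, $j\gs1$ and $i=j-m$, then
$$b_i(x)\ls C_\Lambda\,r_i^{2-n}\int_{B_{r_i}(x)}\pp(y,4\Lambda r_i)\,{\rm d}\mm(y)+C\Lambda^{-2}b_{i,i-l}(x).$$
\end{lem}

\begin{proof}
Work in the picture at $(x,r_i)$, and let $\bar\pp=\theta_j^{-1}\int_{B_1}\pp(\cdot,4\Lambda)\,{\rm d}\mm$. By Lemma \ref{good} and Chebyshev's inequality we can choose $y_0,\dots,y_{n-2}\in B_1$ with $\pp(y_k,4\Lambda)\ls C\bar\pp$, each $u(y_k)$ being at distance at least $c$ from the affine span of its predecessors.

Apply Lemma \ref{poisson} at the scale $4\Lambda$. The functions $h_{y_k}-h_{y_0}$ are harmonic on $B_{2\Lambda}$. They are $\Psi$-close to affine functions with uniformly independent linear parts. Let $h$ be in their span, and let $\nabla u_a$ be the projection of $\nabla h$ in $L^2(B_\Lambda)$ onto the span of the $\nabla u^b$. The vectors $a$ so obtained form an $(n-2)$-dimensional space $L$. If $|a|=1$, then $\int_{B_\Lambda}\mathcal D(h)\ls C_\Lambda\bar\pp$.

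Put $k=h-u_a$. We claim that
\begin{equation}\label{high}
\beta^2:=\fint_{B_\Lambda}|\nabla k|^2\ls C\Lambda^2\fint_{B_\Lambda}|\nabla^2k|^2\ls C_\Lambda\bar\pp+CD_{i-l}[L].
\end{equation}
For the first inequality, rescale $B_\Lambda$ to unit size. The functions $\xi^b=\ip{\nabla k}{\nabla u^b}$ have mean zero, so $\|\xi\|_1\ls C\|\nabla^2k\|_2+\Psi\|\nabla k\|_2$. Combine this with
$$|\nabla k|\ls C|\xi|+C|G-I||\nabla k|,\qquad\|\nabla k\|_2\ls C\|\nabla k\|_1+C\|\nabla^2k\|_2 .$$

By Lemma \ref{chart}(ii) there is an affine $\ell$, of slope at most $C\beta$, with $|k-\ell|\ls C\beta/\Lambda$ on $B_2$. Then $\int_{B_1}\mathcal D(k-\ell)\ls C\beta^2\Lambda^{-2}$ and $\int_{B_1}\mathcal D(\ell)\ls\Psi\beta^2$. Since $u_a=h-(k-\ell)-\ell$, we obtain from \eqref{high}
$$D_i[L]\ls C_\Lambda\bar\pp+C\Lambda^{-2}D_{i-l}[L].$$
By goodness and Lemma \ref{good}, $\theta_{i-l}\ls C\Lambda^\alpha\theta_i'$. So \eqref{angle} gives
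$$D_{i-l}[L]\ls Cb_{i,i-l}/\theta'_i+C\Lambda^\alpha D_i[L].$$
As $\alpha<2$, the last term can be absorbed, and we get $\theta_i''\ls C_\Lambda\bar\pp+C\Lambda^{-2}b_{i,i-l}/\theta_i'$. Multiply by $\theta_i\ls C\theta_j\ls C\theta_i'$.
\end{proof}

\subsection{The main estimate}

Let $O_s=\{x\in B_4(p):|u(x)|<s\}$.

\begin{prop}\label{main}
$\mm(O_2)+\int_{O_2}\Xi\du\ls C\kappa$.
\end{prop}

\begin{proof}
For $E\subset O_3$ put
$$\Sigma(E)=\sum_{j\gs0}r_j^{-2}\int_Eb_j\du,\qquad\mathfrak M(E)=\mm(E)+\int_E\Xi\du+\Sigma(E).$$
These are finite, because on a smooth manifold $\theta_j=O(r_j^2)$. Let $0<\delta<1$, $E'=B_\delta(E)$ and $\kappa_\delta=\kappa\delta^{-C}$. We prove three estimates.

\emph{Step 1.} By Lemma \ref{null} and \eqref{crude}, the scales $r\gs\delta/4$ contribute at most $C\kappa_\delta$ to $\int_ET$. For the other scales, \eqref{carl} allows us to apply Carleson's embedding theorem in $L^{4/3}$ to the function $f^{3/4}1_{E'}$. This gives
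\begin{equation}\label{s1}
\int_ET\du\ls\Psi\,\mathfrak M(E')+C\kappa_\delta .
\end{equation}

\emph{Step 2.} Let $w_j(x)$ be the value of $w$ at $x$ in the picture at $(x,r_j)$. For $j\gs k$ we have $cw_j\ls w_k\ls C2^{\Psi(j-k)}w_j$. By \eqref{anc}, $\alpha>1$ and Lemma \ref{good}, the largest eigenvalue of $U$ is at most
$$\sum_j\frac{w_j\theta_j}{r_j}\ls C\sum_{k\ \rm good}\frac{w_k\theta_k}{r_k}\ls C\sum_k\frac{w_k\theta'_k}{r_k}.$$
For every $k$, the third eigenvalue is at most $\sum_jw_jD_j[L_k]/r_j$. So \eqref{angle} gives
$$\Xi\ls C\sum_{j\gs k}2^{\Psi(j-k)}\frac{w_j^2\,b_{jk}}{r_jr_k}.$$
On a ball of radius $r_j$, the mean of $w_j^2$ is bounded and $\sup b_{jk}\ls C\inf b_{j-2,k-2}$. Integrate, apply \eqref{bjk}, and sum the geometric series in $j-k$. Using \eqref{crude} for the scales $r_k\gs c\delta$, we obtain
\begin{equation}\label{s2}
\int_E\Xi\du\ls C\Sigma(E')+C\kappa_\delta .
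\end{equation}

\emph{Step 3.} Let $Z_k$ be a maximal $r_k$-separated subset of $\{x\in E:(x,k)\text{ is good}\}$. Given $x\in E$ and $j$, take $k$ as in \eqref{anc} and $z\in Z_k$ with $x\in B_{r_k}(z)$. Then
$$b_j(x)\ls C2^{-\alpha(j-k)}\theta_{k-1}(z)\,D_j(x)[L_{k-1}(z)].$$
By \eqref{fub},
$$\Sigma(E)\ls C\sum_k\sum_{z\in Z_k}r_k^{n-2}b_{k-1}(z).$$
The scales with $\Lambda r_k\gs c\delta$ contribute at most $C_\Lambda\kappa_\delta$. For the others use $b_{k-1}\ls Cb_{k-m}$ and Lemma \ref{pinch}. The pinchings at any point add up to at most $\Psi$, because all volume ratios are $\Psi$-close to $1$. The terms $b_{i,i-l}$ are summed by \eqref{fub} and \eqref{bjk}. Hence
\begin{equation}\label{s3}
\Sigma(E)\ls\big(C_\Lambda\Psi+C\Lambda^{-1}\big)\mathfrak M(E')+C_\Lambda\kappa_\delta .
\end{equation}

Since $S\gs-n\kappa$ and $Q\ls C\Xi$, we have $|S|+|Q|\ls S-Q+C\kappa+C\Xi$. Let $2\ls s<s'\ls3$. Apply Lemma \ref{local} at $(p,1)$ with $e=2$, to a cutoff function between $O_s$ and $O_{(s+s')/2}$. Then apply \eqref{s1}--\eqref{s3} with $\delta=c(s'-s)$. Choosing $\Lambda$ large and then $\ep$ small, we arrive at
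$$\mathfrak M(O_s)\ls\tfrac12\mathfrak M(O_{s'})+C\kappa(s'-s)^{-C}.$$
The standard iteration lemma gives $\mathfrak M(O_2)\ls C\kappa$.
\end{proof}

We record what this says at positive scales. For $\phi\in C^1_c(O_{3/2})$ let
$$\mathcal I_r(\phi):=\int\phi\,\big(S_r-\tfrac12|V_r|^2\big)\rho_r\,{\rm d}y .$$

\begin{cor}\label{scales}
There is $\gamma'=\gamma'(n)\in(0,\frac14)$ such that the following hold, with $r$ ranging over $(0,\frac1{10})$ and $y$ over $O_{3/2}$:
\begin{gather}
\int\Big(\sup_r\rho_r|Q_r|+\int|\mathcal T|\,{\rm d}r\Big){\rm d}y\ls C\kappa,\label{a}\\
\iint\big(|\pa_r\bar G|_{\bar G}+|\pa_r\pa_y\bar G|_{\bar G}\big)\,{\rm d}y\,{\rm d}r\ls C,\label{b}\\
\Big|\frac{\rm d}{{\rm d}r}\Big(\mathcal I_r(\phi)-\int\phi\,Q_r\rho_r\,{\rm d}y\Big)\Big|\ls\int|\phi\,\mathcal T|\,{\rm d}y+C\|\phi\|_{C^1}r^{-1/2},\label{c}\\
r^{-2}\int\tau_j^{1+\gamma/2}\du\ls C(\kappa+r^{2\gamma'}).\label{d}
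\end{gather}
In particular, $|\mathcal I_r(\phi)|\ls C\|\phi\|_{C^1}(\kappa+r^{1/2})$.
\end{cor}

\begin{proof}
Estimate \eqref{a} follows from Lemma \ref{null}, Proposition \ref{main} and the maximal inequality in $L^{4/3}$.

By (S) and Lemma \ref{grad}, $r|\pa_r\bar G|+r^2|\pa_r\pa_y\bar G|\ls C\tau_j$ and $r|\pa_y\bar G|\ls C$ in the norms of $\bar G$. With \eqref{carl} this gives \eqref{b}. With \eqref{carl}, \eqref{EH} and \eqref{trans} it gives \eqref{c}. Integrating \eqref{c} from $r=0$, where $\mathcal I_0(\phi)=\int\phi S\du$, gives the last assertion.

For \eqref{d}, use \eqref{anc} and \eqref{fub} as in Step 3:
$$r_j^{-2}\int\theta_j^{1+\gamma/2}\du\ls C\sum_{k\ls j}2^{-\gamma(j-k)/2}\sum_{z\in Z_k}r_k^{n-2}\theta_{k-1}(z).$$
For $k\gs1$ the inner sum is at most $C\mm(O_2)\ls C\kappa$, by goodness and Lemma \ref{good}. So the left side is at most $C(\kappa+r_j^{\gamma/2})$. By H\"older's inequality and \eqref{sigma}, if $\gamma'$ is small then
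$$\tau_j^{1+\gamma/2}\ls Cr_j^{2+2\gamma'}+C\sum_{k\ls j}2^{-(2+2\gamma')(j-k)}\theta_k^{1+\gamma/2}.$$
Integrating proves \eqref{d}.
\end{proof}

\section{The heat kernel in a harmonic chart}

Let $P_t$ be the heat semigroup of $M$. Write $\varsigma=s(1-s)$, and note that $\int_0^1\varsigma\,{\rm d}s=\frac16$. Extend $S_r$ by zero outside $B_2(p)$, and put
$$k_r(x,y):=r^{-n}\psi\big(r^{-1}G_{x,r}^{-1/2}(u(y)-u(x))\big).$$

\begin{prop}\label{heat}
There is $\gamma=\gamma(n)>0$ such that, for $x\in B_1(p)$ and $t=r^2\ls1$,
$$\Big|\int k_r(x,y)\delta_t(y)\du(y)-t\int_0^1\varsigma\,P_{\varsigma t}S_r(x)\,{\rm d}s\Big|\ls C\tau_j(x)^{1+\gamma}.$$
Moreover, $r^2|S_r|+r|V_r|\ls C\tau_j$.
\end{prop}

\begin{proof}
Work in the picture at $(x,r)$. We may assume that $\tau=\tau_j(x)$ is small. Let $R=\tau^{-\beta}$, where $\beta=\beta(n)$ will be chosen small at the end, and write $O^*(a)$ for $O(R^Ca)$. Since $\tau\gs r^2$, the ball $B_{10R}$ lies in the chart.

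\emph{Step 1: a quadratic change of coordinates.}
By Lemma \ref{grad} at the scale $Rr$, on $B_{10R}$ we have $G=I+\ell+\Gamma$. Here $\ell=O^*(\tau^{1/2})$ is affine and $\|\Gamma\|_{L^q}=O^*(\tau)$. Let $\xi$ be a quadratic polynomial of the same size as $\ell$, with $\xi(0)=0$ and $\pa_a\xi_b+\pa_b\xi_a=-\ell_{ab}$. Put
$$\Phi={\rm id}+\xi,\qquad\hat u=\Phi\circ u,\qquad E=\Phi_*G-I,\qquad b=\Delta\hat u .$$
Then $E=E_0+\Phi_*\Gamma$, where $E_0=\Phi_*(I+\ell)-I$. In every $C^k$ norm, $E_0$ is a quadratic polynomial of size $O^*(\tau)$, plus $O^*(\tau^{3/2})$. So $\|E\|_{L^q}=O^*(\tau)$ and $|E|\ls C$.

Use $y=\hat u$ as coordinates from now on. We have ${\rm d}y=(1+\frac12\tr E+O(|E|^2))\du$. Therefore
\begin{equation}\label{drift}
\int b^a\varphi\du=-\int\big(E^{ab}-\tfrac12\delta^{ab}\tr E\big)\pa_b\varphi\,{\rm d}y+O^*(\tau^q)\|\varphi\|_{C^1}.
\end{equation}
The bounded function $b=G^{ab}\pa_{ab}\xi$ differs from the constant $\Delta_0\xi$ by $O^*(\tau)$ in $L^q$. By \eqref{drift} this constant is $O^*(\tau)$, and so $\|b\|_{L^q}=O^*(\tau)$.

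Since $A=I+O^*(\tau^{1/2})$ in $C^k$, in the old coordinates we have
$$\bar G=I+\ell+\psi*\Gamma+O^*(\tau^{3/2})\quad\text{in }C^k .$$
Let $\mathscr LE=\Delta_0\tr E-\pa_{ab}E^{ab}$ be the linearized scalar curvature. The function $\mathscr LE_0$ is constant up to $O^*(\tau^{3/2})$. Computing $S_r$ in the new coordinates, we find
\begin{equation}\label{Sr}
S_r=\psi*\mathscr LE+O^*(\tau^{3/2})\quad\text{in }C^1(B_{3R}).
\end{equation}
Also $V_r=\dv\ell-\frac12\nabla\tr\ell+O^*(\tau)=-\Delta_0\xi+O^*(\tau)$. Running this step with $R=1$ proves the last assertion of the proposition.

\emph{Step 2: comparison of the kernels.}
Let $\bar H_s$ and $\bar P_s$ be the Euclidean heat kernel and semigroup. Let $\chi$ be a cutoff function between $\{|y|\ls R\}$ and $\{|y|\ls2R\}$. For $f$ supported in $\{|y|<R/2\}$ and $s\ls1$, Duhamel's formula reads
\begin{equation}\label{duh}
P_sf-\chi\bar P_sf=\int_0^sP_{s-s'}\big(\chi(E^{ab}\pa_{ab}+b^a\pa_a)\bar P_{s'}f\big){\rm d}s'+O\big(e^{-cR^2}\|f\|_{L^1({\rm d}y)}\big).
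\end{equation}
So the left side is $O^*(\tau)\|f\|_{C^2}$ in $L^1(B_R)$.

By the gradient estimate and Lemma \ref{chart}(i), $H(\cdot,\cdot,s)$ is $\frac12$-H\"older in the coordinates, with norm at most $Cs^{-C}$. Test both variables against approximate identities whose width is a small power of $\tau$. This gives
\begin{equation}\label{ker}
|H(y,z,s)-\bar H_s(y-z)|=O^*(s^{-C}\tau^c)\qquad(|y|,|z|<R/4).
\end{equation}

\emph{Step 3: the trace.}
Let $\varphi=\psi\circ\Phi^{-1}$, which is $k_r(x,\cdot)$ in our coordinates. For a multi-index $J$ of order one or two, put
$$K_J(z,s)=\int\varphi(y)H(y,z,1-s)(\pa_J\bar H_s)(z-y)\,{\rm d}y .$$
Define $\bar K_J$ in the same way with $\bar H$ in place of $H$. We have $|K_J|\ls Cs^{-3/4}$. For $s\ls\frac12$ this follows from H\"older continuity and $\int\pa_J\bar H_s=0$. For $s\gs\frac12$ it follows from ${\rm d}y\ls C\du$. Both $K_J$ and $\bar K_J$ are $O(e^{-cR^2})$ for $|z|\gs R/4$. With \eqref{ker} we get
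$$\int_0^1\sup_z|K_J-\bar K_J|\,{\rm d}s=O^*(\tau^c).$$

In \eqref{duh} take $s=1$, let $f$ tend to the Dirac mass at $y$, evaluate at $y$, and integrate against $\varphi\,{\rm d}y$. The bound on $K_J$ justifies the limit. Since $E$ and $b$ are bounded and $O^*(\tau)$ in $L^q$, we obtain
\begin{multline*}
\int\varphi\,\delta_1\du=\frac12\int\varphi\tr E\,{\rm d}z\\
+(4\pi)^{n/2}\int_0^1\!\!\int\chi\big(E^{ab}\bar K_{ab}+b^a\bar K_a\big){\rm d}z\,{\rm d}s+O^*(\tau^{1+c}).
\end{multline*}
From $\bar H_{1-s}\bar H_s=(4\pi)^{-n/2}\bar H_\varsigma$ we compute
\begin{align*}
(4\pi)^{n/2}\bar K_{ab}&=\big((1-s)^2\pa_{ab}-\tfrac12\delta_{ab}\big)\bar P_\varsigma\varphi,\\
(4\pi)^{n/2}\bar K_a&=(1-s)\pa_a\bar P_\varsigma\varphi .
\end{align*}
An integration by parts in $s$ gives
$$\varphi-\int_0^1\bar P_\varsigma\varphi\,{\rm d}s=-\tfrac12\int_0^1(1-4\varsigma)\Delta_0\bar P_\varsigma\varphi\,{\rm d}s .$$
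Insert these formulas and \eqref{drift}, and use the symmetry $s\leftrightarrow1-s$. The result is
$$\int\varphi\,\delta_1\du=\int_0^1\varsigma\int\chi\,\big(\tr E\,\Delta_0-E^{ab}\pa_{ab}\big)\bar P_\varsigma\varphi\,{\rm d}z\,{\rm d}s+O^*(\tau^{1+c}).$$

On the right we may replace $\varphi$ by $\psi$, at the cost $O^*(\tau^{3/2})$. By \eqref{Sr}, the main term becomes $\int_0^1\varsigma\bar P_\varsigma(\chi S_r)(0)\,{\rm d}s$. The function $S_r$ is bounded, and it is $O^*(\tau)$ in $C^1(B_{3R})$. Hence
$$\bar P_\varsigma(\chi S_r)(0)=P_\varsigma S_r(x)+O^*(\tau^{1+c}).$$
Indeed, if $\varsigma$ exceeds a small power of $\tau$ we use \eqref{ker}, and otherwise we compare both sides with $S_r(x)$. Choosing $\beta$ small completes the proof.
\end{proof}

Let $\phi\in C^1_c(B_1(p))$, and put $k_r^*\phi=\int\phi(x)k_r(x,\cdot)\du(x)$. Integrate Proposition \ref{heat} against $\phi$. We have $|P_{\varsigma t}\phi-\phi|\ls Cr\|\phi\|_{C^1}$, and $\int|S_r|\du\ls Cr^{-\sigma}$ by \eqref{carl}. The mean of $|\rho_r/\rho-1|$ on $B_r(x)$ is at most $C\tau_j(x)^{1/2}$. Therefore, for $r<\frac1{10}$,
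\begin{equation}\label{int}
\Big|\int k_r^*\phi\,{\rm d}\nu_t-\frac16\mathcal I_r(\phi)\Big|\ls\frac{C\|\phi\|_\infty}{r^2}\int_{B_{2r}({\rm supp}\,\phi)}\tau_j^{1+\gamma}\du+C\|\phi\|_{C^1}r^{1/2}.
\end{equation}

\begin{cor}\label{epsreg}
If there is an $(\ep,\kappa)$-chart at $p$, then
$$|\nu_t|(B_{1/2}(p))\ls C(\kappa+t^{\gamma'})\qquad\text{for all }t\ls1 .$$
\end{cor}

\begin{proof}
Take $\phi\gs0$ equal to $1$ on $B_{3/4}(p)$. For $r<\frac1{10}$ we have $k_r^*\phi\gs\frac12$ on $B_{1/2}(p)$. Combine \eqref{int} with Corollary \ref{scales} and the lower bound in \eqref{cy}. For larger $r$ use \eqref{cy} alone.
\end{proof}

\section{Harmonic charts near a singular axis}

Near a singular axis, Corollary \ref{epsreg} has to be summed over arbitrarily many scales. This requires charts whose defect $\kappa$ is linear in the pinching. From now on $\ep=\ep(n)$ is fixed.

\begin{prop}\label{axis}
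For each $c_0>0$ there are $\delta,\lambda,C>0$, depending on $n,{\rm v},c_0$, with the following property. Let $\Ric_M\gs-\kappa$ with $0<\kappa\ls\delta$, and let $\mu(B_1(y_0))\gs{\rm v}$. Let $x,y_1,\dots,y_{n-2}\in B_1(y_0)$. Suppose that a $\delta$-approximation from $B_{100}(y_0)$ to the ball about a vertex of $\R^{n-2}\times C_\Theta$ takes
\begin{itemize}
\item the points $y_k$ to the axis, each at distance at least $c_0$ from the affine span of its predecessors;
\item the point $x$ to a point at distance at least $c_0$ from the axis.
\end{itemize}
Then $(M,\lambda^{-2}g)$ has an $(\ep,C\pp)$-chart at $x$, where $\pp=\sum_k\pp(y_k,10)$.
\end{prop}

\begin{proof}
By volume convergence, $\pp\ls\Psi(\delta)$. Apply Lemma \ref{poisson} at the scale $10$. Let $h=h_{y_0}$. Let $u_1,\dots,u_{n-2}$ be linear combinations of the $h_{y_k}-h_{y_0}$; their coefficients can be chosen bounded, and constants can be added to $h$ and the $u_c$, so that the functions
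$$\ip{\nabla u_c}{\nabla u_d}-\delta_{cd},\qquad\ip{\nabla h}{\nabla u_c}-u_c,\qquad|\nabla h|^2-2h$$
have mean zero on $B_6(y_0)$. Let $\mathcal E$ be the sum of their absolute values, of $|\nabla^2h-g|$, and of the $|\nabla^2u_c|$. By the Poincar\'e inequality,
\begin{equation}\label{Ebound}
\int_{B_6(y_0)}\Big(\mathcal E^2+\Ric^\kappa(\nabla h,\nabla h)+\sum_c\Ric^\kappa(\nabla u_c,\nabla u_c)\Big)\du\ls C\pp .
\end{equation}

Put $s=h-\frac12|u|^2$. As $\delta\to0$, the map $u$ approaches the projection to the axis, and $2s$ approaches the squared distance from the axis. The vector field
$$W=*({\rm d}s\wedge{\rm d}u_1\wedge\dots\wedge{\rm d}u_{n-2}),$$
defined up to sign, plays the role of the rotation field. Its direction is the only one missing from \eqref{Ebound}. Let $B$ be a small ball of definite radius about $x$. It is almost Euclidean, and $s\gs c$ on it. Lemma \ref{rot} in the appendix gives
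\begin{equation}\label{RicW}
\int_B\Ric^\kappa(W,W)\du\ls C\pp .
\end{equation}

Below we shrink $B$ by a bounded factor several times. On $B$ put $\varrho=\sqrt{2s}$, $e_1=\nabla\varrho$, $e_2=W/\varrho$ and $\xi=e_2^\flat/\varrho$. The fields $e_1,e_2,\nabla u_c$ are bounded, and orthonormal up to $O(\mathcal E)$. Differentiating,
$$\nabla(e_1+ie_2)=-i\,\xi\otimes(e_1+ie_2)+O(\mathcal E),\qquad{\rm d}\xi=O(\mathcal E).$$

Take any $(\ep,\ep)$-chart on $B$, and let $e<2$ be so close to $2$ that $e^*=ne/(n-e)>2$. The Euclidean Sobolev--Poincar\'e inequality for forms \cite{il93} gives a function $\vartheta$ with $\|\xi-{\rm d}\vartheta\|_{L^{e^*}}\ls C\|{\rm d}\xi\|_{L^e}$ in the coordinates. By Lemma \ref{chart}(iii) and H\"older's inequality, $\int_B|\xi-{\rm d}\vartheta|^2\du\ls C\pp$ in the metric $g$.

Hence the field $Z=e^{i\vartheta}(e_1+ie_2)$ satisfies, by \eqref{Ebound} and \eqref{RicW},
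$$\int_B\Big(|\nabla Z|^2+\Ric^\kappa(Z,\bar Z)+|Z-\nabla(\varrho e^{i\vartheta})|^2\Big)\du\ls C\pp .$$
Let $z$ be the harmonic function on $B$ with the boundary values of $\varrho e^{i\vartheta}$. Since $\|\dv Z\|_2^2\ls C\pp$, the field $Z'=Z-\nabla z$ satisfies $\|Z'\|_2^2\ls C\pp$. It has the same curl and divergence as $Z$. So Bochner's formula for one-forms, with a cutoff function, gives
$$\int\big(|\nabla Z'|^2+\Ric^\kappa(Z',\bar Z')\big)\du\ls C\pp$$
on a smaller ball. Thus $({\rm Re}\,z,{\rm Im}\,z,u_1,\dots,u_{n-2})$ is, after translation and rescaling, the required chart.
\end{proof}

\section{The two-term Weyl law}

For fixed $t$, the measure $\nu_t$ and the pinching are continuous under noncollapsed convergence. So we can apply Corollary \ref{epsreg} and Proposition \ref{axis} to $X$, by applying them to the approximating manifolds. We write $r=\sqrt t$.

\begin{proof}[Proof of Theorem \ref{thm1.2}(i)]
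By scaling and \eqref{cy}, it suffices to bound $|\nu_t|(B_1(p))$. Apply Theorem \ref{neck} with $\eta$, and then $\delta$, small. By Corollary \ref{epsreg} and \eqref{cy}, $|\nu_t|(B_{r_b}(x_b))\ls Cr_b^{n-2}$.

Consider a neck region, rescaled so that $r_a=1$. Divide it into the layers
$$\mathcal N_a^j=\{x\in\mathcal N_a\cap B_1(x_a):2^{-j-1}<d(x,\mathcal C_a)\ls2^{-j}\}.$$
Let $x\in\mathcal N_a^j$ and let $y$ be a nearest center, so that $r_y\ls2^{-j}$. By (N1), at scales comparable to $2^{-j}$ around $y$, the space is $\Psi(\delta)$-close to $\R^{n-2}\times C_\Theta$ with $c\ls\Theta\ls1-c(\eta)$. The nearby centers are almost vertices, so they are $\Psi(\delta)$-close to the axis.

Apply (N2) to $B_{2^{1-j}}(y)$ if $j\gs4$, and to $B_1(x_a)$ otherwise. It shows that $x$ is at distance at least $2^{-j-2}$ from the axis. In particular $B_{c2^{-j}}(x)$ is almost Euclidean.

Let $K=K(n)$ be large, and let $j\gs j_0(n)$. By (N2), the centers within $2^{-j}$ of any $(n-3)$-plane of the axis carry at most the fraction $C(n)/K<\frac14$ of $\cc_a(B_{K2^{-j}}(y))$. So in this ball we can choose uniformly independent centers $y_0,\dots,y_{n-2}$ at which $\pp(\cdot,20K2^{-j})$ is at most twice its $\cc_a$-mean. Apply Proposition \ref{axis} with unit length $2K2^{-j}$, and then Corollary \ref{epsreg}. We obtain
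$$|\nu_t|(B_{c2^{-j}}(x))\ls C\int_{B_{K2^{-j}}(y)}\pp(\cdot,20K2^{-j})\,{\rm d}\cc_a+C2^{-j(n-2)}(4^jt)^{\gamma'}.$$

By (N2), $\mathcal N_a^j$ is covered by at most $C2^{j(n-2)}$ such balls, with bounded overlap of their enlargements. Together with \eqref{cy} this gives
\begin{equation}\label{layer}
|\nu_t|(\mathcal N^j_a)\ls C\pp_j+C\min\{(4^jt)^{\gamma'},(4^jt)^{-1}\}.
\end{equation}
Here $\pp_j=\int_{B_{3/2}(x_a)}\pp(\cdot,20K2^{-j})\,{\rm d}\cc_a$ for $j\gs j_0$, and $\pp_j=1$ for $j<j_0$. Since the pinching telescopes, $\sum_j\pp_j\ls C$. Scaling back, $|\nu_t|(\mathcal N_a\cap B_{r_a}(x_a))\ls Cr_a^{n-2}$. Now sum over $a$ and $b$.
\end{proof}

By (i), every sequence $t\to0$ has a subsequence along which $\nu_t$ converges weakly. The next two lemmas show that the limit does not depend on the subsequence.

\begin{lem}\label{reg}
Any two subsequential limits $\nu,\nu'$ agree on $\mathcal R$.
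\end{lem}

\begin{proof}
Let $x_0\in\mathcal R$. After rescaling, the $M_i$ carry $(\ep,\ep)$-charts $u_i$ at points converging to $x_0$. Pass to a subsequence such that $u_i$ converges to a map $u$, and the smoothings $\bar G_i$ converge in $C^\infty_{\rm loc}(\{|y|<\frac32\}\times(0,\frac1{10}))$ to some $\bar G$. By Lemma \ref{chart}(i), $u$ is a homeomorphism onto its image.

By Fatou's lemma, \eqref{a}--\eqref{c} hold for $\bar G$. By \eqref{b}, for almost every $y$, the matrix $\bar G(y,r)$ converges as $r\to0$ to a positive definite limit, and $\pa_y\bar G(y,r)$ converges too. So $\rho_rQ_r$ converges almost everywhere, and by \eqref{a} the convergence is dominated. The right side of \eqref{c} is integrable in $r$. Hence
$$\mathcal I(\phi):=\lim_{r\to0}\mathcal I_r(\phi)$$
exists for every $\phi\in C_c^1$.

Let $\ep'>0$, and let $\phi$ be supported in the open set $O=B_{1/4}(x_0)\cap\{\Theta>1-\ep'\}$. There is $r_0>0$ such that, for large $i$, all volume ratios of $M_i$ near ${\rm supp}\,\phi$ exceed $1-2\ep'$ at the scales below $r_0$.

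We claim that near ${\rm supp}\,\phi$, for small $r$ and large $i$, the conclusions of Lemma \ref{chart}(i) hold with $\Psi=\Psi(\ep')$, and $\tau_j\ls\Psi(\ep')$. Indeed, let $\ep'\to0$ and $r/r_0\to0$. The pictures subconverge to $\R^n$ with a harmonic map of subquadratic growth. This map is linear, and by the normalization it is an isometry.

It follows that $|k_r^*\phi-\phi|\ls\Psi(\ep')\|\phi\|_\infty+Cr\|\phi\|_{C^1}$. In \eqref{int} use $\tau_j^{1+\gamma}\ls\Psi(\ep')\tau_j^{1+\gamma/2}$ and \eqref{d}. Let $i\to\infty$ and then $t\to0$. We get
$$\Big|\int\phi\,{\rm d}\nu-\frac16\mathcal I(\phi)\Big|\ls\Psi(\ep')\|\phi\|_\infty ,$$
and the same for $\nu'$. Such functions $\phi$ are dense in $C_c(O)$. Therefore
$$|\nu-\nu'|(\mathcal R\cap B_{1/4}(x_0))\ls|\nu-\nu'|(O)\ls\Psi(\ep').$$
Let $\ep'\to0$.
\end{proof}

\begin{lem}\label{sing}
Every subsequential limit $\nu$ equals $\frac\pi3(\Theta^{-1}-\Theta)\HH^{n-2}$ on $\mathcal S$.
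\end{lem}

\begin{proof}
It suffices to prove this on $\mathcal S'=\{\Theta\ls1-\ep'\}\cap B_1(p)$ for each $\ep'>0$. Take $\eta$ and $\delta$ in the proof of (i) so small that the closures of the balls $B_{r_b}(x_b)$ and of the layers $\mathcal N_a^j$ miss $\mathcal S'$. Fix large numbers $A,\Lambda,J$ and put
$$\mathcal K=\bigcup_{a\ls A}\mathcal C_{0,a}\cap\overline B_{5r_a/4}(x_a),\qquad\cc=\sum_{a\ls A}\cc_a|_{B_{3r_a/2}(x_a)} .$$
As $A\to\infty$, the compact sets $\mathcal K$ exhaust $\HH^{n-2}$-almost all of $\mathcal S'$.

\emph{Step 1: the mass near $\mathcal K$.}
Let $c_\Lambda(\Theta)$ be the integral of $\delta_1$ over the ball of radius $\Lambda$ about the vertex of $C_\Theta$. We claim that
\begin{equation}\label{tube}
\nu_t|_{B_{\Lambda r}(\mathcal K)}\rightharpoonup c_\Lambda(\Theta)\,\HH^{n-2}|_{\mathcal K}.
\end{equation}
For continuous $\phi$, Fubini's theorem gives
$$\int_{B_{\Lambda r}(\mathcal K)}\phi\,{\rm d}\nu_t=\int\Big(\int_{B_{2\Lambda r}(y)\cap B_{\Lambda r}(\mathcal K)}\frac{\phi(x)\,{\rm d}\nu_t(x)}{\cc(B_{2\Lambda r}(x))}\Big){\rm d}\cc(y).$$
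The inner integral is bounded, by (i) and (N2). If $y\notin\mathcal K$, it vanishes for small $t$.

On $\mathcal K$ we have $\cc=f\HH^{n-2}$ with $1\ls f\ls A$. At $\HH^{n-2}$-a.e.\ $y\in\mathcal K$, the space $X$ blows up to $\R^{n-2}\times C_{\Theta(y)}$. The set $\mathcal K$ blows up into the axis, because $\Theta\ls1-c(\eta)$ on $\mathcal K$. Since $\mathcal K$ is rectifiable, Kirchheim's theorem \cite{kir94} and the density theorems show that, at almost every such $y$, the measure $\cc$ blows up to $f(y)\HH^{n-2}$ on the whole axis. Then $\mathcal K$ blows up to the whole axis as well.

By heat kernel convergence and translation invariance along the axis, the inner integral tends to $\phi(y)c_\Lambda(\Theta(y))/f(y)$. Dominated convergence proves \eqref{tube}.

\emph{Step 2: the remaining mass.}
Up to a $\mu$-null set, $B_1(p)\setminus B_{\Lambda r}(\mathcal K)$ is covered by four sets.

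(1) The balls $B_{r_b}(x_b)$ with $b\ls A$, and the layers $\mathcal N_a^j$ with $a\ls A$ and $j\ls J$. Their union has compact closure disjoint from $\mathcal S'$, so it contributes nothing to $\nu|_{\mathcal S'}$.

(2) The balls $B_{r_a}(x_a)$ and $B_{r_b}(x_b)$ with indices above $A$. By (i), their $|\nu_t|$-measure tends to $0$ as $A\to\infty$, uniformly in $t$.

(3) The layers with $a\ls A$, $j>J$ and $2^{-j}r_a\gs\Lambda r/8$. By \eqref{layer}, their $|\nu_t|$-measure is at most $C\Lambda^{-2\gamma'}$ plus a term which is independent of $t$ and tends to $0$ as $J\to\infty$.

(4) The points $x\in\mathcal N_a\cap B_{r_a}(x_a)$, $a\ls A$, with $d(x,\mathcal C_a)<\Lambda r/8$ and $d(x,\mathcal K)\gs\Lambda r$. For such $x$, (N2) gives $\cc_a(B_{\Lambda r/2}(x))\gs c(\Lambda r)^{n-2}$. All of this mass sits on centers with $0<r_y\ls\Lambda r$. So this set has volume at most
$$C(\Lambda r)^2\sum_{a\ls A}\cc_a\big(\{y\in B_{3r_a/2}(x_a):0<r_y\ls\Lambda r\}\big)=o(t).$$
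By \eqref{cy}, its $|\nu_t|$-measure tends to $0$.

Let $t\to0$ along the subsequence, and then let $J$, $\Lambda$ and $A$ tend to infinity in this order. We find $\nu|_{\mathcal S'}=c_\infty(\Theta)\HH^{n-2}|_{\mathcal S'}$. The classical computation on a flat cone \cite{kac66,che83} reads
$$\int_{C_\Theta}\Big(H(x,x,t)-\frac1{4\pi t}\Big)\du=\frac1{12}\Big(\frac1\Theta-\Theta\Big).$$
Hence $c_\infty(\Theta)=\frac\pi3(\Theta^{-1}-\Theta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.2}(ii), (iii) and of Theorem \ref{thm1.1}]
By Lemmas \ref{reg} and \ref{sing}, $\nu_t$ converges to a measure $\nu_X$ satisfying (iii). By \cite{cy81}, $\delta_t$ is at least its value on hyperbolic space, which is $-\frac{n(n-1)}6t+O(t^2)$. This gives the lower bound in (ii).

If $X$ is compact, then
$$(4\pi t)^{n/2}\sum_je^{-\lambda_jt}=\HH^n(X)+t\,\nu_t(X).$$
The expansion follows with $a(X)=\nu_X(X)$. The uniform bound follows from (i) and a covering.
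\end{proof}

\appendix

\section{The Ricci curvature in the direction of rotation}

We keep the notation of the proof of Proposition \ref{axis}.

\begin{lem}\label{rot}
Let $\chi(s,u)$ be smooth and supported in $\{s\ls2,\ |u|\ls2\}$. Assume that $F:=\pa_s\chi$ vanishes for $s\ls s_0$, where $s_0>0$. Then
$$\Big|\int_{B_6(y_0)}F\Ric(W,W)\du\Big|\ls C_\chi\,\pp .$$
\end{lem}

Choosing $F\ls0$ with $F\ls-1$ on $B$ gives \eqref{RicW}. The lemma is suggested by the contracted Bianchi identity, tested with the field $\chi\nabla s$. That argument would leave curvature terms in the error, so we integrate by parts directly.

\begin{proof}
The function $\chi$ has compact support in $B_6(y_0)$. Write $I\equiv I'$ if $\int(I-I')\du=O(\pp)$. Repeated indices $c,d\in\{1,\dots,n-2\}$ are summed, and subscripts on functions of $(s,u)$ denote derivatives. Put
$$A^c=\nabla^2u_c,\qquad A=\nabla^2h-g-u_cA^c .$$
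These tensors are trace free and $O(\mathcal E)$. On them, a subscript $0$ means insertion of $\nabla s$, and a subscript $d$ means insertion of $\nabla u_d$. We have
\begin{gather*}
\nabla^2s=g-{\rm d}u_c\otimes{\rm d}u_c+A,\qquad\Delta s=2+O(\mathcal E),\qquad|\nabla s|^2=2s+O(\mathcal E),\\
E_c:=\ip{\nabla s}{\nabla u_c}=O(\mathcal E),\qquad E_{cd}:=\ip{\nabla u_c}{\nabla u_d}-\delta_{cd}=O(\mathcal E).
\end{gather*}

\emph{Step 1.}
Let $\zeta={\rm d}u_1\wedge\dots\wedge{\rm d}u_{n-2}$. Then $\nabla W=J+K$, where
$$JX=*(X\wedge\zeta),\qquad KX=*(AX\wedge\zeta+{\rm d}s\wedge\nabla_X\zeta).$$
Here $J$ is skew and $K=O(\mathcal E)$. Since $\dv W=0$ and $WF=0$,
\begin{align*}
F\Ric(W,W)&\equiv\nabla^2F(W,W)-F\tr(\nabla W\circ\nabla W)\\
&\equiv F_s|W|^2+F_sA(W,W)+F_cA^c(W,W)+F|J|^2+2F\ip JK .
\end{align*}
Since ${\rm d}\zeta=0$, we have $\dv(FJ^{\top}W)=F_s|W|^2+F|J|^2+F\ip JK$. On the support of $F$, up to $O(\mathcal E^2)$,
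$$A(W,W)=-A_{00}-2sA_{dd},\qquad\ip JK=-A_{dd}+A^c_{0c},$$
and the first formula holds for $A^c$ as well. Therefore
\begin{equation}\label{target}
F\Ric(W,W)\equiv-F_s(A_{00}+2sA_{dd})-F_c(A^c_{00}+2sA^c_{dd})+F(A^c_{0c}-A_{dd}).
\end{equation}

\emph{Step 2.}
Put $f=2\chi+2sF$ and $\varphi=2F+2sF_s$, so that $f_s=\varphi+2F$. We claim that each of the following is $\equiv0$:
\begin{align*}
I_1&=-FA_{dd}+F_sA_{00}+F_cA_{0c}-FA^c_{0c},\\
I_2&=-\chi_cA^c_{dd}+F_cA^c_{00}+\chi_{cd}A^c_{0d},\\
I_3&=f_sA^c_{0c}+f_dA^c_{cd},\\
I_4&=-\varphi(A_{cc}+A^c_{0c})+F_c(A_{0c}+A^c_{00})-2FA^c_{0c},\\
I_5&=-f_c(A^c_{dd}+A^d_{cd})+2\chi_{cd}A^c_{0d}.
\end{align*}

We have $\dv A^c=\Ric(\nabla u_c,\cdot)$ and $\dv A=\Ric(\nabla s,\cdot)-A^c(\nabla u_c,\cdot)$. Test the second identity with $F\nabla s$, and the first with $\chi_c\nabla s$ and with $f\nabla u_c$. The Ricci terms are $\equiv0$, by \eqref{Ebound} and the Cauchy--Schwarz inequality for $\Ric^\kappa$. This gives $I_1\equiv I_2\equiv I_3\equiv0$.

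The fields $Z_c=F_c\nabla s-\varphi\nabla u_c$ and $Z_{cd}=\chi_{cd}\nabla s-f_c\nabla u_d$ have divergence $O(\mathcal E)$. Hence
$$\ip{\nabla E_c}{Z_c}\equiv0,\qquad\ip{\nabla E_{cd}}{Z_{cd}}\equiv0 .$$
The second relation is $I_5\equiv0$. The first gives $I_4\equiv0$, because
$$\nabla E_c=-E_{cd}\nabla u_d+A\nabla u_c+A^c\nabla s$$
and $\varphi E_{cc}\equiv\dv(F\nabla s)E_{cc}\equiv-2FA^c_{0c}$.

Finally, the right side of \eqref{target} equals $-I_1-2I_2+I_3+I_4+I_5$.
\end{proof}

\end{document}
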